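# Symbolic powers can compute

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every polynomially bounded function computable in space $O(\log n)$ is, up to a linear term, the regularity of the symbolic powers $I^{(n)}$ of a homogeneous ideal. Every positive bounded function in this class is exactly a symbolic depth function. Conversely, over $\mathbb Q$ these invariants are always computable in space $O(\log^2 n)$. We prove that it is undecidable whether $\operatorname{reg} I^{(n)}$ grows linearly. We also construct prime ideals in $N$ variables whose $n$-th symbolic powers need $n^{2^{\varepsilon N}}$ generators, which is optimal up to the constant $\varepsilon$. Finally, we give negative answers to the corresponding growth questions for form ideals and local Hilbert coefficients of ordinary powers.

## 1. Introduction

Let $S$ be a standard graded polynomial ring in $N$ variables over a field, and let $I$ be a nonzero proper homogeneous ideal. Its symbolic powers are
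$$I^{(n)}=\bigcap_{\mathfrak p\in \operatorname{Min}(I)}(I^nS_{\mathfrak p}\cap S).$$
We write $\mu(I)$ for the minimal number of generators and $d(I)$ for the largest degree of a minimal generator.

Cutkosky, Herzog and Srinivasan [CHS] compared the growth of symbolic powers, and of form ideals of powers, with that of ordinary powers. If $\bigoplus I^{(n)}$ is finitely generated, then the regularity is eventually quasi-linear, the depth is eventually periodic, and $\mu(I^{(n)})=O(n^{N-1})$. The basic problem is what survives without finite generation. The best previous results known to us are the following.

* **Regularity.** Herzog, Hoa and Trung [HHT] asked whether $\operatorname{reg}I^{(n)}=O(n)$. Hà and T. N. Trung [HT] recently gave counterexamples with quadratic growth. One is an ideal proposed in [HNN], and another is a prime ideal in five variables.
* **Depth.** Nguyen and N. V. Trung [NT] realized every eventually periodic positive function as $\operatorname{depth}S/I^{(n)}$, over a transcendental extension of the ground field. They asked whether any function that is not eventually periodic occurs.
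* **Generators.** Montaño [Mo] proved that $\mu(I^{(n)})$ is polynomially bounded. A polynomial bound on $d(I^{(n)})$ is due to Asgharzadeh (see [HT, §1.1]). It remained open whether the symbolic analytic spread $\inf\{a:\mu(I^{(n)})=O(n^{a-1})\}$ is at most $N$; see [DM, Conjecture 5.1] and [Mo].
* **Form ideals.** In the graded case, the Hilbert coefficients of $S/I^n$ are eventually polynomial in $n$ [HPV]. Herzog, Puthenpurakal and Verma asked whether this holds in local rings. That question was the starting point of [CHS].

Let $\mathcal L$ be the class of polynomially bounded functions $\mathbb Z_{>0}\to\mathbb Z_{\ge0}$ that a Turing machine computes from the binary expansion of $n$ using $O(\log n)$ tape cells. Define $\mathcal L^2$ in the same way with $O(\log^2n)$ cells.

Unless stated otherwise, **$k$ is a field that is not algebraic over a finite field**, for example any field of characteristic zero.

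**Theorem A.**

1. *Let $f,g\in\mathcal L$, with $g$ positive and bounded. There are a polynomial ring $S$ over $k$, a homogeneous ideal $I\subset S$ without embedded primes, and integers $\alpha,\beta$ such that*
$$\operatorname{reg}I^{(n)}=f(n)+\alpha n+\beta,\qquad \operatorname{depth}S/I^{(n)}=g(n)\qquad\text{for all }n\ge1.$$
2. *Conversely, for every homogeneous ideal over $\mathbb Q$, the functions $\operatorname{reg}I^{(n)}$ and $\operatorname{depth}S/I^{(n)}$ belong to $\mathcal L^2$.*

Over $\mathbb Q$, this describes the symbolic depth functions, and the regularity functions modulo linear terms, up to the gap between $\mathcal L$ and $\mathcal L^2$. For example:

* the regularity can grow like $n\log n$, $n^{3/2}$ or $n^{100}$;
* the sequence $\operatorname{reg}I^{(n)}/n$ can be bounded without converging;
* the depth can equal $2$ when $n$ is prime and $1$ otherwise, which answers the question of Nguyen and Trung.

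**Theorem B.** *No algorithm decides, given a homogeneous ideal $I\subset S=\mathbb Q[x_1,\dots,x_{21}]$, whether $\operatorname{reg}I^{(n)}=O(n)$. No algorithm computes $\lim_n\operatorname{depth}S/I^{(n)}$, even among the ideals for which this limit exists.*

**Theorem C.** *There is an absolute constant $\varepsilon>0$ with the following property. Over every field and for every sufficiently large $N$, there is a homogeneous prime ideal $P$ in $N$ variables such that*
$$\mu(P^{(n)}),\quad d(P^{(n)}),\quad \operatorname{reg}P^{(n)}\ \ge\ n^{2^{\varepsilon N}}\qquad\text{for all }n\gg0.$$

All three invariants are $O(n^{N2^{N+1}})$ for every ideal (§5). So the worst growth exponent in $N$ variables is $2^{\Theta(N)}$. In particular, the symbolic analytic spread of a prime can be exponential in the dimension.

For an ideal $J$ of a power series ring, let $J^*$ be its form ideal, which is generated by the lowest-degree forms of the elements of $J$.

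**Theorem D.**

1. *Over every field and for large $N$, there is an ideal $J$ in a power series ring in $N+1$ variables with $\mu((J^n)^*)\ge n^{2^{\varepsilon N}}$ for $n\gg0$. The same bound holds for the reverse lexicographic initial ideals of the powers of some homogeneous ideal in $N+1$ variables.*
2. *There is an ideal $J\subset R=\mathbb C[[x_1,\dots,x_4]]$ such that the constant term of the Hilbert–Samuel polynomial of $R/J^n$ is not eventually a quasi-polynomial in $n$.*

The ideals in Theorems A(1) and B are not radical. We do not know whether those statements hold for primes.

**Method.** We start with nine points on a plane cubic, a classical source of infinite generation. Modulo a linear form, their $n$-th symbolic power is $(x^{3n})+(x,y)^{3n+1}$. The extra generator $x^{3n}$ allows linear equations independent of $n$ to express that a polynomial does not involve a given variable. This is the zero test of a counter machine.

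To pass from linear equations to ideals, we adapt devices used in [HNTT], [NT] and [HNN]. Our primes come from symmetric powers of modules, as in Roberts [Ro]. The lower bound in Theorem C uses a variant of the construction of Mayr and Meyer [MM].

## 2. The realization theorem

Fix $A=k[t_1,\dots,t_s]$ with $s\ge2$, and positive integers $c,D,\delta$. A *cubical system of type* $(c,D,\delta)$ consists of:

* a matrix $p$ over $A[u_1,\dots,u_c]$ with $b\geq1$ rows, whose entries are homogeneous of degree $\delta$ in the $t$'s and have degree at most $D$ in each $u_i$;
* for each column $j$, a face $\sigma_j$ of the cube $[0,1]^c$, that is, a product of factors $\{0\}$, $\{1\}$ and $[0,1]$.

Its *size* is the number of rows plus the number of columns.

For $\Delta\subset\mathbb R_{\geq 0}^c$, let $\Pi(\Delta)$ be the $k$-span of the monomials $u^\nu$ with $\nu\in\Delta\cap\mathbb Z^c$. Give the $u_i$ degree zero. For each $m\ge1$, multiplication by $p$ is a map of graded free $A$-modules
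$$\Phi_m:\ \bigoplus_j A(-\delta)\otimes\Pi(m\sigma_j)\longrightarrow \big(A\otimes\Pi([0,m+D]^c)\big)^b .$$
Put $C_m=\operatorname{coker}\Phi_m$. This module is nonzero because $\delta>0$.

**Theorem 2.1.** *There is a constant $\kappa\geq 0$, depending only on $(c,D,\delta)$, with the following property. For every cubical system of this type there are a homogeneous ideal $I$ without embedded primes, in a polynomial ring $S$ with $s+3c+9$ variables, and integers $\alpha,\beta$, such that for all $n\ge1$*
$$\operatorname{depth}S/I^{(n)}=\operatorname{depth}C_{3n+1}+1,$$
$$\operatorname{reg}I^{(n)}=\operatorname{reg}C_{3n+1}+\alpha n+\beta\quad\text{whenever }\operatorname{reg}C_{3n+1}>\kappa .$$
*Over $\mathbb Q$, the ideal $I$ can be computed from the system.*

Depth and regularity are determined by local cohomology. So for a module that is finite over a polynomial subring, they can be computed over that subring. Unlabelled tensor products are over $k$.

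## 3. Proof of the realization theorem

Throughout this section, $m=3n+1$.

### 3.1. Nine points

Choose $\lambda\in k^*$ of infinite order, and let $R=k[x,y,z]$. The irreducible cubic $\omega=x^3-(x+y)yz$ is parametrized by
$$\tau\mapsto(\tau^2-\tau:\tau:(\tau-1)^3).$$
The values $\tau=\lambda,\lambda^2,\dots,\lambda^9$ give nine distinct smooth points of the cubic, none on the line $z=0$. Let $\mathfrak a$ be their ideal and $\mathcal I$ their ideal sheaf.

**Lemma 3.1.** *For $n\ge1$, the ideal $\mathfrak a^{(n)}$ has depth $2$ and regularity $m$, and $H^1(\mathcal I^n(l))=0$ for $l\ge3n$. Moreover*
$$\mathfrak a^{(n)}/z\mathfrak a^{(n)}\cong M_n:=(x^{m-1})+(x,y)^m\subset k[x,y].$$

*Proof.* A form $h$ of degree $l$ pulls back to a polynomial in $\tau$ of degree at most $3l$. The constant term of this polynomial is $(-1)^l$ times its coefficient of $\tau^{3l}$.

Suppose $h\in\mathfrak a^{(n)}$ and $l\le3n$. The pullback is divisible by $\prod_{i=1}^9(\tau-\lambda^i)^n$. If it were nonzero, we would get $l=3n$ and $\lambda^{45n}=1$, which is impossible. So $h\in\omega\,\mathfrak a^{(n-1)}$. By induction, $\mathfrak a^{(n)}$ vanishes in degrees below $3n$ and equals $k\omega^n$ in degree $3n$.

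The ring $R/\mathfrak a^{(n)}$ is Cohen–Macaulay of dimension one and multiplicity $9\binom{n+1}2$, and $z$ is a nonzerodivisor on it. Its Hilbert function in degree $3n$ is $\binom{3n+2}2-1=9\binom{n+1}2$, so it is constant from that degree on. Thus $R/(\mathfrak a^{(n)},z)$ vanishes in degrees above $3n$. Since $\omega\equiv x^3 \pmod z$, all the assertions follow. ∎

### 3.2. From a system to a module

Put $\gamma=c+2$ and $\Lambda=R^{\otimes\gamma}$, with variables $x_i,y_i,z_i$ for $0\le i\le c+1$. Let
$$H_n=(\mathfrak a^{(n)})^{\otimes\gamma}\subset\Lambda .$$
This ideal is the intersection of the $n$-th powers of $9\gamma$ fixed linear primes of height two. It has regularity $\gamma m$ and depth $2\gamma$. The ring $B=A\otimes\Lambda$ is bigraded by the degrees in $A$ and in $\Lambda$.

**Proposition 3.2.** *For every cubical system there is a bigraded $B$-module $L$, killed by all the $z_i$, with a finite bigraded free presentation $F_1\xrightarrow{\phi}F_0\to L\to0$, such that for all $n\geq1$*
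$$L\otimes_\Lambda H_n\cong C_m\oplus(\text{a finite free }A\text{-module})$$
*as bigraded $A$-modules. Here $C_m$ is placed in $\Lambda$-degree $\gamma(m+D)$.*

*For an integer $\kappa\geq0$ depending only on the type, the modules $F_0,F_1$ are generated in total degrees at most $\kappa$, the free summand is generated in total degrees at most $\gamma m+\kappa$, and $\operatorname{rank}F_1\le\kappa\cdot(\text{size})$.*

*Proof.* Put $\mathfrak n_i=(x_i,y_i)$, $\mathfrak n=\sum\mathfrak n_i$ and $\mathfrak c=\sum_i\big((z_i)+\mathfrak n_i^{D+2}\big)$. By Lemma 3.1,
$$X:=H_n/\mathfrak cH_n=\overline M^{\otimes\gamma},\qquad\text{where }\overline M=M_n/(x,y)^{D+2}M_n .$$
The module $\overline M$ agrees with $M_n$ in degrees up to $m+D$, and it vanishes above degree $m+D+1$.

Call a family of graded submodules $Y\subset X$, one for each $n$, *definable* if
$$Y=(\pi\otimes_\Lambda X)\big(\ker(\rho\otimes_\Lambda X)\big)$$
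for some maps $\rho:G\to G'$ and $\pi:G\to\Lambda$ of finite graded free $\Lambda$-modules **independent of $n$**. Thus membership in $Y$ means that a fixed graded system of linear equations has a solution in $X$.

Adding auxiliary unknowns shows that definability is preserved by sums, intersections, and multiplication by fixed homogeneous ideals. For the same reason, a defining system may require that a fixed homogeneous linear combination of its unknowns lie in a definable submodule.

*Step 1: polynomials of bounded degree.* We have
$$\overline M_{\ge m}=\{h\in\overline M:\ xyh\in(x^2,y^2)\overline M\}.$$
Indeed, every monomial of degree at least $m+2$ is $x^2$ or $y^2$ times a monomial of degree at least $m$. On the other hand, $x^my$ is not in the span of $x^{m+1}$ and $x^{m-1}y^2$.

Hence $X^0:=(\overline M_{\ge m})^{\otimes\gamma}$ is definable. So are $X^l:=(\mathfrak n_0\cdots\mathfrak n_{c+1})^lX^0$ and $\mathfrak nX^l$.

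Let $V_a$ be the space of polynomials in $u_0,\dots,u_{c+1}$ of degree at most $a$ in each variable. For $0\le l\le D$, the quotient $X^l/\mathfrak nX^l$ is the component of $X$ of multidegree $(m+l,\dots,m+l)$. Setting $x_i=1$ and $y_i=u_i$ identifies
$$X^l/\mathfrak nX^l=V_{m+l}.$$
For a fixed $v\in V_l$, the multiplication $v:V_m\to V_{m+l}$ is induced by the homogenization of $v$ to multidegree $(l,\dots,l)$. Call a subspace of $V_m$ definable if its preimage in $X^0$ is definable.

*Step 2: faces.* The polynomials in $V_m$ not involving $u_i$ form a definable subspace. Its preimage is $(X^0\cap x_iX)+\mathfrak nX^0$, because $\overline M_{m-1}=kx^{m-1}$.

Next fix $1\le i\le c$, and let $h\in V_m$ not involve $u_{c+1}$. The variables $u_0$ and $u_i$ have equal exponents in every monomial of $h$ if and only if
$$h-h'=(u_0u_i-u_{c+1})h''\tag{1}$$
for some $h',h''\in V_m$, with $h'$ involving neither $u_0$ nor $u_i$. For one direction, substitute $u_{c+1}=u_0u_i$ in (1). For the other, obtain $h'$ from $h$ by replacing $u_0u_i$ with $u_{c+1}$. Equation (1) can be read in $X^1/\mathfrak nX^1$, so this condition is definable.

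For a face $\sigma$, consider the $h\in V_m$ satisfying the following conditions:

* $h$ does not involve $u_{c+1}$;
* $h$ does not involve $u_i$ if the $i$-th factor of $\sigma$ is $\{0\}$;
* $u_0$ and $u_i$ have equal exponents in every monomial of $h$ if the $i$-th factor is $\{1\}$.

Their preimage $Y_\sigma\subset X^0$ is definable. Taking the coefficient of $u_0^m$ maps $Y_\sigma$ onto $\Pi(m\sigma)$.

*Step 3: the matrix.* The submodule $W=x_0X+\mathfrak nX^D$ is definable and multigraded. In multidegree $(m+D,\dots,m+D)$, the projection $X\to X/W$ takes the coefficient of $u_0^{m+D}$.

Let $\tilde p$ be the homogenization of $u_0^Dp$ to multidegree $(D,\dots,D)$, and put $Y=\bigoplus_jY_{\sigma_j}$. The map
$$\tilde p:A\otimes Y\to A\otimes(X/W)^b$$
kills $\mathfrak nX^0$ in each summand. By Step 2, its image is a copy of the image of $\Phi_m$. Hence its cokernel is $C_m\oplus(\text{free})$. The free part comes from the other multidegrees and from the monomials involving $u_{c+1}$.

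*Step 4: a presentation independent of $n$.* Let $(\rho_Y,\pi_Y)$ and $(\rho_W,\pi_W)$ be the direct sums of the maps defining the summands of $Y$ and $W^b$. Consider the bihomogeneous matrix over $B$
$$\phi_0(a,a')=\big(\rho_Ya,\ \rho_Wa',\ \tilde p\,\pi_Ya+\pi_Wa'\big).$$

We use a fact of linear algebra. Let $\rho:U\to U'$ be $k$-linear and let $\psi:A\otimes U\to A\otimes U''$ be $A$-linear. The snake lemma gives an exact sequence
$$0\to\operatorname{coker}(\psi|_{A\otimes\ker\rho})\to\operatorname{coker}(A\otimes\rho,\psi)\to A\otimes\operatorname{coker}\rho\to0,$$
which splits because its last term is free. With Step 3, this gives $\operatorname{coker}(\phi_0\otimes_\Lambda X)\cong C_m\oplus(\text{free})$.

So $L=\operatorname{coker}\phi_0\otimes_\Lambda\Lambda/\mathfrak c$ has the required property. We present it by adjoining to $\phi_0$ the generators of $\mathfrak c$ in each row. Apart from $\tilde p$, which has total degree $\delta+\gamma D$, all the blocks come from a finite list depending only on $c$ and $D$. Also $X$ vanishes above degree $\gamma(m+D+1)$. These facts give the stated bounds. ∎

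### 3.3. From a module to an ideal

Let $\Omega=\ker\phi$. We first place $\Omega$ in a free module generated in a single bidegree. Embed each summand of $F_1$ in a free module of rank two by
$$a\mapsto(t_1^iz_0^ja,\ t_2^iz_1^ja),$$
with suitable $i,j\ge0$ depending on the summand. This gives a bigraded embedding $F_1\subset F$, where all basis elements of $F$ have the same bidegree, of total degree $e\le\kappa$.

The two monomials are coprime, so $F/F_1$ and $F/\Omega$ are torsion-free. They are also nonzerodivisors modulo $H_nB$. Thus $\Omega_n:=\Omega\cap H_nF$ equals $\Omega\cap H_nF_1$, and we have an exact sequence
$$0\to\Omega_n\to F_1\otimes_\Lambda H_n\to F_0\otimes_\Lambda H_n\to L\otimes_\Lambda H_n\to0.\tag{2}$$

Put $S=B[v_1,v_2,w]$, $\mathfrak v=(v_1,v_2)$ and $d=4\operatorname{rank}F$. In $B[v_1,v_2]$ let
$$Q_0=(v_1^4,\,v_1^3v_2,\,v_1v_2^3,\,v_2^4)\,(v_1^4,v_2^4)^{d/4-1}.$$
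This ideal is generated by the $v_1^iv_2^{d-i}$ with $i\not\equiv2\pmod 4$. It satisfies $\mathfrak v^{d+1}\subset Q_0$ and $Q_0^j=\mathfrak v^{dj}$ for $j\ge2$.

Identify $\mathfrak v^d/Q_0$ with $F(e-d)$, and let $Q\subset\mathfrak v^d$ be the preimage of $\Omega$. Then $Q$ is a homogeneous ideal, and $Q^j=\mathfrak v^{dj}$ for $j\ge2$. Define
$$\mathfrak q=(Q,w^d),\qquad I=H_1S\cap\mathfrak q .$$

For $i<dn$, the coefficient of $w^i$ in $\mathfrak q^n$ is $Q^{n-\lfloor i/d\rfloor}$. So $S/\mathfrak q^n$ is a finite torsion-free $B$-module, and $\mathfrak q^n$ is $(v_1,v_2,w)$-primary. Therefore $I$ has no embedded primes, and
$$I^{(n)}=H_nS\cap\mathfrak q^n.$$

Let $\mathfrak q_0\subset k[v_1,v_2,w]$ be the monomial ideal $(Q_0,w^d)$. The ideals $\mathfrak q^n$ and $\mathfrak q_0^nS$ differ only in the coefficients of $w^i$ for $d(n-1)\le i<dn$. This gives an exact sequence of graded $S$-modules
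$$0\to A\otimes H_n\otimes\mathfrak q_0^n\to I^{(n)}\to\Omega_n(e-dn)\otimes k[w]/(w^d)\to0,\tag{3}$$
where $v_1$ and $v_2$ kill the last term.

*Depth.* The last term of (2) has depth equal to $\operatorname{depth}C_m\le s$. The two middle terms have depth $s+2\gamma\ge s+6$. Hence $\operatorname{depth}\Omega_n=\operatorname{depth}C_m+2$. The first term of (3) has depth $s+2\gamma+1$, so $\operatorname{depth}I^{(n)}=\operatorname{depth}C_m+2$. This proves the depth formula.

*Regularity.* Suppose $\operatorname{reg}C_m>\kappa$. Then the last term of (2) has regularity $\operatorname{reg}C_m+\gamma(m+D)$. This exceeds $\gamma m+\kappa$, which bounds the regularity of the middle terms. Hence
$$\operatorname{reg}\Omega_n=\operatorname{reg}C_m+\gamma(m+D)+2 .$$

The Artinian ring $k[v_1,v_2,w]/\mathfrak q_0^n$ has top degree $dn+d-1$. So the first term of (3) has regularity $\gamma m+dn+d$. The last term has regularity $\operatorname{reg}\Omega_n-e+dn+d-1$, which is larger because $e\le\kappa$. Therefore
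$$\operatorname{reg}I^{(n)}=\operatorname{reg}C_m+(3\gamma+d)n+\gamma(D+1)+d-e+1 .$$

Over $\mathbb Q$ we take $\lambda=2$. The construction then uses only explicit matrices, kernels and intersections of ideals, so it is effective. This proves Theorem 2.1. ∎

## 4. Counter machines

A *counter machine* has finitely many states and $c$ counters with values in $\mathbb Z_{\geq0}$. Each non-halting state $q$ carries one of the following instructions:

* add $1$ to counter $i$ and go to $q'$;
* if counter $i$ is zero go to $q'$, and otherwise subtract $1$ from it and go to $q''$;
* emit a *tick* and go to $q'$.

We start the machine in a state $q_0$ with counters $(m,0,\dots,0)$, where $m=3n+1$. Call the machine *bounded* if, for every $n\ge1$, it halts and no counter ever exceeds $m$.

For every $f\in\mathcal L$ there is a bounded machine that ticks exactly $f(n)$ times. If $f$ is a bounded function, there is also a bounded machine without ticks whose halting state records $f(n)$.

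This is the standard simulation of Turing machines by counters [Mi], [FMR]. The two halves of a tape of length $O(\log n)$ are stored as integers below $m^a$, for a fixed $a$. Each such integer is stored as $a$ digits in base $m$. The machine keeps a copy of $m$, so it can increment and decrement these integers and test them for zero.

### 4.1. The system of a machine

To a bounded machine we attach a cubical system of type $(c,1,1)$. It has one row for each state $q$, with basis vector $e_q$, and the following columns.

| Operation | Column | Face |
|---|---|---|
| start | $-t_1e_{q_0}$ | the vertex $(1,0,\dots,0)$ |
| increment | $t_1(e_q-u_ie_{q'})$ | the cube |
| test, zero branch | $t_1(e_q-e_{q'})$ | the facet $\nu_i=0$ |
| test, nonzero branch | $t_1(u_ie_q-e_{q''})$ | the cube |
| tick | $t_1e_q-t_2e_{q'}$ | the cube |
| exit from a halting state $q$ | $t_1e_q$ | the cube |

**Lemma 4.1.** *Suppose the run on input $m$ has $\tau$ ticks. Then $\ker\Phi_m$ is free. It has a basis consisting of some constant vectors with start coordinate $0$, and one vector whose nonzero entries have degree $\tau$ and whose start coordinate is $t_1^\tau$. If the exit column of the final state of the run is deleted, only the constant vectors with start coordinate $0$ remain.*

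*Proof.* The basis elements $u^\nu e_q$ of the target of $\Phi_m$ are configurations of the machine. The basis elements of the source are arrows: the start arrow, steps between configurations, and exits. Every configuration has at most one outgoing arrow. All steps of the run occur, since the machine is bounded.

An element of the kernel assigns weights in $A$ to the arrows, subject to one equation at each configuration. The equation says that the outgoing weight is the sum of the incoming weights, where incoming ticks are multiplied by $t_2/t_1$.

Follow arrows of nonzero weight backwards. We reach either the start arrow or a directed cycle. Since outgoing arrows are unique, the arrow we began with lies on the run or on that cycle. The run and the cycles are pairwise disjoint, because the run halts.

Along each of them, the weight is multiplied by $t_2/t_1$ after a tick and is otherwise unchanged. So a cycle containing a tick has weight zero, and a cycle without ticks has an arbitrary constant weight. The weights on the run form an $A$-multiple of the vector whose entries go from $t_1^\tau$ to $t_2^\tau$. If the exit is deleted, the weights on the run must vanish. ∎

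### 4.2. Proof of Theorem A(1)

Put $s=\max g+1$. Choose a bounded machine $\mathcal M$ that ticks $f(n)$ times. Choose a bounded machine $\mathcal M'$ without ticks, with halting states $h_2,\dots,h_s$, that halts in $h_{j(n)}$, where $j(n)=s+1-g(n)$.

We may assume that both machines have $c$ counters. Let $\kappa$ be the constant for type $(c,1,1)$. By adding states, make $\mathcal M$ tick $\tau=f(n)+\kappa+2$ times. This does not change the type.

By Lemma 4.1, the cokernel for $\mathcal M$ has a resolution of the form
$$0\to A(-1-\tau)\oplus A(-1)^{a_2}\to A(-1)^{a_1}\to A^{a_0}.$$
So it has projective dimension $2$ and regularity $\tau-1$.

Next take the block sum of $s$ copies of the system of $\mathcal M'$. In the $i$-th copy, delete the exit columns of the states $h_j$ with $j<i$. Add one row, with entry $t_i$ in the start column of the $i$-th copy and zeros elsewhere.

By Lemma 4.1, the kernel of this system is the direct sum of copies of $A(-1)$ and the syzygy module of $t_1,\dots,t_{j(n)}$. The Koszul complex shows that its cokernel has projective dimension $j(n)\ge2$ and regularity $0$.

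For the block sum of the two systems we therefore have
$$\operatorname{reg}C_m=f(n)+\kappa+1,\qquad\operatorname{depth}C_m=s-j(n)=g(n)-1 .$$
Now apply Theorem 2.1. ∎

### 4.3. Proof of Theorem B

It is undecidable whether a two-counter machine $\mathcal T$, started with empty counters, halts [Mi]. Given $\mathcal T$, we build bounded machines $\mathcal M$ and $\mathcal M'$ with three counters. Both simulate $\mathcal T$ on counters 2 and 3, and decrement counter 1 before each simulated step.

If counter 1 runs out, then $\mathcal M$ halts and $\mathcal M'$ halts in $h_3$.

If $\mathcal T$ halts first, leaving a value $l$ in counter 1, then $\mathcal M'$ halts in $h_2$. In that case $\mathcal M$ clears counter 2 and ticks $l+(l-1)+\dots+1$ times, by moving the value back and forth between counters 1 and 2.

Apply §4.2 with $s=c=3$. We obtain, effectively, an ideal in $s+3c+9=21$ variables. If $\mathcal T$ never halts, its symbolic powers have linear regularity and $\operatorname{depth}S/I^{(n)}=1$ for all $n$. If $\mathcal T$ halts, the regularity grows quadratically and the depth is eventually $2$. ∎

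## 5. Upper bounds and proof of Theorem A(2)

Let $I$ be a homogeneous ideal in $N$ variables over any field. Let $U$ be the complement of the union of its minimal primes. The $U$-torsion of $\operatorname{gr}_IS$ is a finitely generated graded ideal, so it is killed by one form $g\in U$. Hence $g\,(I^{(n)}\cap I^j)\subset I^{j+1}$ for $j<n$, and
$$I^{(n)}=I^n:g^n=I^n:g^\infty=(I^n,1-tg)S[t]\cap S.\tag{4}$$

We now argue as in [Mo]. By Dubé's theorem [Du], an ideal in $N+1$ variables generated in degrees at most $a$ has a Gröbner basis in degrees at most $2(a^2/2+a)^{2^N}$, for any monomial order. By elimination, $I^{(n)}$ has a Gröbner basis in degrees at most $\Delta=O(n^{2^{N+1}})$.

Thus $\mu(I^{(n)})\le(\Delta+1)^N$. The Taylor resolution of the initial ideal gives $\operatorname{reg}I^{(n)}\le N\Delta$. These are the upper bounds quoted after Theorem C.

Now work over $\mathbb Q$, and choose $g$ and the generators of $I$ with integer coefficients. Depth and regularity are determined by the Koszul homology of $S/I^{(n)}$, which vanishes above degree $n^{O(1)}$. By (4), multiplication by $g^n$ identifies $S/I^{(n)}$ with a shift of $(g^nS+I^n)/I^n$.

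In each relevant degree, the dimensions of the terms of the Koszul complex and the ranks of its differentials are therefore differences of ranks of explicit integer matrices. These matrices have size $n^{O(1)}$. Up to sign, their nonzero entries are coefficients of $g^n$ or of products of $n$ generators of $I$.

Iterated products and characteristic polynomials of integer matrices lie in uniform $\mathrm{NC}^2$, so they are computable in space $O(\log^2\ell)$ on inputs of length $\ell$ [Co]. Iterated products give the required coefficients. The characteristic polynomial of $M^{\mathsf T}M$ gives the rank of a matrix $M$. Here $\ell=n^{O(1)}$, and we compose a bounded number of these procedures by recomputing intermediate entries when needed. The total space is $O(\log^2n)$. ∎

## 6. Prime ideals of maximal growth

### 6.1. Transfer to primes

We keep the notation of §3.

**Lemma 6.1.** *There is a rank two vector bundle $\mathcal Z$ on $\mathbb P^2$ with the following property. For $n\ge1$, put $E_n=\bigoplus_lH^0((\operatorname{Sym}^n\mathcal Z)(l))$. Then $M_n$ is a graded direct summand of $E_n/zE_n$.*

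*Proof.* Since $H^2(\mathcal O)=0$, the Serre construction gives a locally free extension $0\to\mathcal O\to\mathcal Z\to\mathcal I\to0$. Since $\mathcal I$ is locally a complete intersection, there are exact sequences
$$0\to\operatorname{Sym}^{n-1}\mathcal Z\to\operatorname{Sym}^n\mathcal Z\to\mathcal I^n\to0 .$$
By Lemma 3.1 and induction, $H^1((\operatorname{Sym}^n\mathcal Z)(l))=0$ for $l\ge3n$. As $\mathfrak a^{(n)}$ begins in degree $3n$, the map $E_n\to\mathfrak a^{(n)}$ is onto.

On the line $z=0$, the sequence becomes a split sequence of trivial bundles. So
$$E_n/zE_n\subset k[x,y]^n\oplus k[x,y],$$
and the projection to the second summand has image $M_n$.

This submodule contains the first summand in every degree $l\ge3n$, because $H^1((\operatorname{Sym}^{n-1}\mathcal Z)(l-1))=0$. Hence it contains $0\oplus M_n$, and the projection onto $M_n$ splits. ∎

**Proposition 6.2.** *For every cubical system there are a homogeneous prime $P$ in $N\le s+7\gamma+1+2\kappa\cdot(\text{size})$ variables and a constant $a>0$ such that*
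$$\mu(P^{(j)})\ge a\,j^{-N}\dim_k\operatorname{Tor}_2^A(C_{3n+1},k)\qquad\text{whenever }n\geq 1\text{ and }j>\gamma n.$$

*Proof.* Since $k$ is infinite, a large twist of $\mathcal Z^\vee$ is generated by four sections. So $\mathcal Z$ is a subbundle of some $\mathcal O(l_0)^4$. Up to a shift by $l_0n$, the module $E_n$ is then a submodule of the forms of degree $n$ over $R$ in four variables $\xi$, with torsion-free quotient.

Take a group $\xi^{(i)}$ of four variables for each of the $\gamma$ factors of $\Lambda$. Take variables $\eta$ forming a basis of $F$, and one more variable $\zeta$. Let $K=\operatorname{Frac}B$. Let $\mathfrak P\subset K[\xi,\eta,\zeta]$ be generated by the $\gamma$ copies of $E_1$, by $\Omega$, and by $\zeta$, all regarded as linear forms. Put
$$P=\mathfrak P\cap B[\xi,\eta,\zeta].$$

The ideal $P$ is prime. It is a minimal prime of a multihomogeneous ideal, so it is homogeneous separately in the variables of $A$, the variables of $\Lambda$, and each group of new variables. The powers of $\mathfrak P$ are primary, so $P^{(j)}=\mathfrak P^j\cap B[\xi,\eta,\zeta]$.

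Consider the component of $P^{(j)}$ of multidegree $(n,\dots,n,1,j-\gamma n-1)$ in the new variables. We claim that it is $\ker(\phi\otimes_\Lambda E_n^{\otimes\gamma})$, up to a shift of size $O(n)$. Let $G$ be the free $B$-module of forms of multidegree $(n,\dots,n)$ in $\xi$. Each inclusion in
$$\ker(\phi\otimes_\Lambda E_n^{\otimes\gamma})\subset F_1\otimes_\Lambda E_n^{\otimes\gamma}\subset F_1\otimes_BG\subset F\otimes_BG$$
has torsion-free cokernel. So the kernel is the intersection of its $K$-span with $F\otimes_BG$. Its $K$-span, multiplied by $\zeta^{j-\gamma n-1}$, is the corresponding component of $\mathfrak P^j$. This proves the claim.

Now take the part of $\Lambda$-degree $\gamma(m+D)$. We obtain an exact sequence of finite graded $A$-modules
$$0\to\Omega'\to G_1\to G_0\to T\to0,$$
where $G_0,G_1$ are free and $T$ is the corresponding part of $L\otimes_\Lambda E_n^{\otimes\gamma}$. The $z_i$ kill $L$. So Lemma 6.1 and Proposition 3.2 show that $C_m$ is a direct summand of $T$. Hence
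$$\mu_A(\Omega')\ge\dim_k\operatorname{Tor}_2^A(C_m,k).$$

Finally, $\Omega'$ is a multihomogeneous component of $P^{(j)}$ of degree $O(j)$ in the variables outside $A$. It is generated over $A$ by products of generators of $P^{(j)}$ with monomials of degree $O(j)$. Thus $\mu_A(\Omega')\le O(j^N)\,\mu(P^{(j)})$. ∎

### 6.2. A system with many syzygies

We use a variant of the Mayr–Meyer relations [MM] and include the verification. For $0\le l\le r$, take variables $\mathsf s_l,\mathsf f_l,\mathsf c_{li},\mathsf b_{li}$ with $1\le i\le4$. A *rule* allows us to replace one monomial factor by another, in either direction. The rules of level $0$ are
$$\mathsf s_0\mathsf c_{0i}\sim\mathsf f_0\mathsf c_{0i}\mathsf b_{0i}^m .$$
Write the variables of level $l$ in lower case and those of level $l+1$ in upper case. The rules of level $l+1$ are
$$\mathsf S\sim\mathsf{sc}_1,\quad\mathsf{fc}_1\sim\mathsf{sc}_2,\quad\mathsf{fc}_2\sim\mathsf{fc}_3,\quad\mathsf{sc}_3\mathsf b_1\sim\mathsf{sc}_2\mathsf b_4,\quad\mathsf{sc}_2\sim\mathsf{fc}_4,\quad\mathsf{sc}_4\sim\mathsf F,$$
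$$\mathsf{fc}_2\mathsf C_i\mathsf b_2\sim\mathsf{fc}_2\mathsf C_i\mathsf b_3\mathsf B_i\qquad(1\le i\le4).$$

**Lemma 6.3.** *Put $e=m^{2^l}$. The rules of level at most $l$ connect $\mathsf s_l\mathsf c_{li}$ to $\mathsf f_l\mathsf c_{li}\mathsf b_{li}^{e}$. These are the only monomials in their class that involve $\mathsf s_l$ or $\mathsf f_l$, even if negative exponents are allowed on $\mathsf b_{l1},\dots,\mathsf b_{l4}$.*

*Proof.* The case $l=0$ is clear. Assume the statement for $l$.

Starting from $\mathsf{SC}_i$, we reach $\mathsf{sc}_2\mathsf b_1^e\mathsf C_i$. Applying the chain
$$\mathsf{sc}_2\mathsf b_1\mathsf C_i\sim\mathsf{fc}_2\mathsf b_1\mathsf b_2^e\mathsf C_i\sim\mathsf{fc}_3\mathsf b_1\mathsf b_3^e\mathsf C_i\mathsf B_i^e\sim\mathsf{sc}_3\mathsf b_1\mathsf C_i\mathsf B_i^e\sim\mathsf{sc}_2\mathsf b_4\mathsf C_i\mathsf B_i^e$$
$e$ times, we reach $\mathsf{sc}_2\mathsf b_4^e\mathsf C_i\mathsf B_i^{e^2}\sim\mathsf{FC}_i\mathsf B_i^{e^2}$.

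For uniqueness, call a monomial *marked* if it involves $\mathsf S,\mathsf F,\mathsf s$ or $\mathsf f$. We claim that every marked monomial in a chain starting at $\mathsf{SC}_i$ has the form $q\,\mathsf b_1^{a_1}\cdots\mathsf b_4^{a_4}\mathsf C_i\mathsf B_i^{a}$, with $q$ and the exponents as in the following table.

| $q$ | $(a_1+a_4,\ a_2+a_3,\ a-a_3-ea_4)$ |
|---|---|
| $\mathsf S,\ \mathsf{sc}_1$ | $(0,0,0)$ |
| $\mathsf{fc}_1,\ \mathsf{sc}_2,\ \mathsf{fc}_4$ | $(e,0,0)$ |
| $\mathsf{fc}_2,\ \mathsf{fc}_3$ | $(e,e,0)$ |
| $\mathsf{sc}_3$ | $(e,0,e)$ |
| $\mathsf{sc}_4,\ \mathsf F$ | $(0,0,e^2)$ |

Consecutive marked monomials are joined either by one rule of level $l+1$ or by a sequence of lower rules. By induction, such a sequence either has no net effect or exchanges $\mathsf{sc}_j$ with $\mathsf{fc}_j\mathsf b_j^e$. These four exchanges and the rules of level $l+1$ all preserve the table. This proves the claim.

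If $q$ is $\mathsf S$ or $\mathsf F$, the nonnegative exponents $a_1,\dots,a_4$ must vanish. Then $a=0$ or $a=e^2$ respectively. ∎

Now put $e=m^{2^r}$, $x=\mathsf b_{r1}$ and $y=\mathsf b_{r2}$. Add variables $\mathsf g,x',y'$, and put $\theta=xx'-yy'$. Let $J_m$ be generated by the binomials of all rules of level at most $r$, together with
$$\mathsf g-\mathsf f_r\mathsf c_{r1},\qquad \mathsf g-\mathsf f_r\mathsf c_{r2},\qquad \mathsf s_r.$$

**Lemma 6.4.** *The ideal $J_m:\theta\mathsf g$ needs at least $e$ generators.*

*Proof.* By Lemma 6.3, $\mathsf gx^e$ and $\mathsf gy^e$ lie in $J_m$.

Let $v$ be a monomial in $x,y,x',y'$ outside $(x^e,y^e)$. Consider the class of $\mathsf gv$ under all the binomial relations. By Lemma 6.3, its only members involving $\mathsf g,\mathsf s_r$ or $\mathsf f_r$ are $\mathsf gv$, $\mathsf f_r\mathsf c_{r1}v$ and $\mathsf f_r\mathsf c_{r2}v$. Indeed, reaching $\mathsf s_r$ would require a negative exponent of $x$ or $y$.

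The functional that sums the coefficients over this class therefore vanishes on $J_m$. So $v$ does not occur in any element of $J_m:\mathsf g$. Consequently, setting all other variables to zero maps $J_m:\theta\mathsf g$ onto the ideal $(x^e,y^e):\theta$ of $k[x,y,x',y']$.

It remains to show that the kernel of $\theta$ on $k[x,y,x',y']/(x^e,y^e)$ needs $e$ generators. In $(x,y)$-degrees below $e-1$ the kernel is zero. In $(x,y)$-degree $2e-1-j$, for $1\le j\le e$, the map is a $(j-1)\times j$ bidiagonal matrix with entries $x'$ and $-y'$. Its kernel is generated over $k[x',y']$ by one vector of degree $j-1$. These $e$ independent vectors all have total degree $2e-2$, the least degree in the kernel. So they are minimal generators. ∎

### 6.3. Proof of Theorem C

Fix $r\geq1$. Over the polynomial ring containing $J_m$, with one more variable $u$, consider the linear equations
$$\alpha_iu^m=\beta_i+(u-1)h_i=\beta_i'+(u-\mathsf b_{0i})h_i'\qquad(1\le i\le4),$$
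$$\alpha\,\theta\mathsf g+\sum_{v}\alpha_v\,v+\sum_{i=1}^4\mathsf c_{0i}(\beta_i\mathsf s_0-\beta_i'\mathsf f_0)=0 .$$
Here $v$ runs over the generators of $J_m$ other than the four of level $0$. These generators do not depend on $m$.

Give the unknowns $\alpha_iu^m$ the face $\{1\}$, the unknowns $h_i,h_i'$ the face $[0,1]$, and all other unknowns the face $\{0\}$. The first equations are solvable exactly when $\beta_i=\alpha_i$ and $\beta_i'=\alpha_i\mathsf b_{0i}^m$. So the coordinate $\alpha$ maps the solution module onto $J_m:\theta\mathsf g$.

Homogenize all coefficients to degree $5$ with a new variable, keeping $\deg u=0$. Setting the new variable to $1$ maps the new solution module onto the old one. We obtain a cubical system of type $(1,1,5)$, with $s$ and size both $O(r)$. By Lemma 6.4, $\mu(\ker\Phi_m)\ge m^{2^r}$. The source of $\Phi_m$ has rank $O(m)$, so
$$\dim_k\operatorname{Tor}_2^A(C_m,k)\ge m^{2^r}-O(m).$$

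Apply Proposition 6.2 with $\gamma=3$ and $n=\lfloor(j-1)/3\rfloor$. We get a homogeneous prime $P$ in at most $a_0r$ variables, for an absolute constant $a_0$, with
$$\mu(P^{(j)})\ge j^{\,2^r-a_0r-1}\qquad(j\gg0).\tag{5}$$

For an arbitrary field $k_0$, carry out the construction over $k=k_0(\lambda)$. Contract $P$ to the polynomial ring over $k_0[\lambda]$ and homogenize. The symbolic powers of the resulting prime give those of $P$ after dehomogenizing and localizing. So (5) holds over $k_0$ with two more variables.

Given a large $N$, take $r=\lfloor(N-2)/a_0\rfloor$ and add unused variables. We have $\mu(P^{(j)})\le(d(P^{(j)})+1)^N$ and $d(P^{(j)})\le\operatorname{reg}P^{(j)}$. Hence (5) gives all three bounds with $\varepsilon=1/(2a_0)$. ∎

## 7. Form ideals: proof of Theorem D

In this section the field is arbitrary. Let $\psi:S[t]\to S[t]$ be the $S$-algebra map with $t\mapsto t^2$. For a homogeneous ideal $J$, put $J'=\psi(J)S[t]$. Then $(J')^n=(J^n)'$. Form ideals and Hilbert–Samuel polynomials at the origin are unchanged by completion, so we work with polynomials.

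**Lemma 7.1.** *Let $K=J:t^\infty$, and let $\overline K\subset S$ be its image modulo $t$. Setting $t=1$ maps $(J')^*$ onto $\overline K$. It also maps $\operatorname{in}(J)$ onto $\operatorname{in}(\overline K)$, for the reverse lexicographic order with $t$ last. Moreover $(K')^*=\overline KS[t]$.*

*Proof.* Give $t$ weight $1$ and the other variables weight $2$. Then $J'$ is weighted homogeneous, so $(J')^*$ is spanned by the leading forms of its weighted homogeneous elements. These elements are $\psi(h)$ and $t\psi(h)$, for forms $h\in J$.

Write $h=t^ih_1$ with $t\nmid h_1$. The leading form of $\psi(h)$ is $t^{2i}\,h_1|_{t=0}$, and $\operatorname{in}(h)=t^i\operatorname{in}(h_1|_{t=0})$. The forms $h_1$ that occur are exactly the forms of $K$ not divisible by $t$. All the assertions follow. ∎

*Proof of Theorem D(1).* Take $P$ as in Theorem C. Take $g$ as in (4), of degree $e\geq1$, and let $J=(P,t^e-g)$.

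Since $t^e\equiv g$ modulo $J$, the ideal $K_n=J^n:t^\infty$ equals $J^n:g^\infty$. The ring $S[t]$ is finite free over $S[t']$, where $t'=t^e-g$. So $K_n$ is the extension of $\sum_{i=0}^nt'^{\,i}P^{(n-i)}S[t']$. Setting $t'=0$ shows that $\mu(K_n)\ge\mu(P^{(n)})$.

Since $t$ is a nonzerodivisor modulo $K_n$, we have $\mu(\overline K_n)=\mu(K_n)$. By Lemma 7.1, both $((J')^n)^*$ and $\operatorname{in}(J^n)$ need at least $\mu(P^{(n)})$ generators. ∎

*Proof of Theorem D(2).* By [CHST], there is a homogeneous ideal $J\subset\mathbb C[x_1,x_2,x_3,t]$ with the following property. If $K_n$ is the saturation of $J^n$ and $\ell_n$ is the length of $K_n/J^n$, then $\ell_n/n^4$ has an irrational limit. In particular, $\ell_n$ is not eventually a quasi-polynomial.

The powers of $J$ have only finitely many associated primes in total. So after a linear change of coordinates, $K_n=J^n:t^\infty$ for all $n$.

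Write $\mathrm{HS}(\mathfrak b)$ for the Hilbert–Samuel polynomial at the origin of the quotient by an ideal $\mathfrak b$. By Lemma 7.1, $(K_n')^*=\overline K_nS[t]$. This ideal has the same Hilbert function as $K_n$, so $\mathrm{HS}(K_n')=\mathrm{HS}(K_n)$.

The map $\psi$ is free of rank two, so $K_n'/(J')^n$ has length $2\ell_n$. By the Artin–Rees lemma, a submodule of finite length contributes exactly its length to the Hilbert–Samuel polynomial. Therefore
$$\mathrm{HS}((J')^n)=\mathrm{HS}(K_n)+2\ell_n=\mathrm{HS}(J^n)+\ell_n .$$

The coefficients of $\mathrm{HS}(J^n)$ are eventually polynomial in $n$, by the graded theorem of [HPV] applied after adjoining one variable. Hence the constant term of $\mathrm{HS}((J')^n)$ is not eventually a quasi-polynomial. ∎
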